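\documentclass{amsart}
\usepackage{amssymb}
\newtheorem*{wtw}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{tw}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[lem]{Definition}
\newtheorem*{rems}{Remarks}

\title{A Kan--Thurston theorem for $7$-systolic complexes and groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every $k$, each finite simplicial complex has the homology of a finite $k$-large complex of the same dimension, with arbitrary local coefficients. Hence the Kan--Thurston theorem holds for torsion-free hyperbolic groups and for locally $CAT(-1)$ complexes. This answers a question of Leary. We also embed every torsion-free hyperbolic group in an acyclic one, and we realize the cohomology of every finite connected complex by the ideal boundary of a $7$-systolic complex.
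\end{abstract}

\maketitle

\section{Introduction}

A flag simplicial complex is \emph{$k$-large} if it has no induced cycle of length $4,\dots,k-1$. T.~Januszkiewicz and J.~\'Swi\k{a}tkowski \cite{JS} and F.~Haglund \cite{H} showed that for $k\geq 6$ this condition acts as an upper curvature bound. A finite connected $k$-large complex is aspherical, and for $k\geq 7$ its fundamental group is torsion-free and hyperbolic. Such groups exist in every cohomological dimension. In terms of homotopy they are very special: D.~Osajda \cite{O} proved that their ideal boundaries are strongly hereditarily aspherical.

In this paper we show that their homology is not restricted at all. Call a map \emph{acyclic} if it induces an isomorphism on homology with every system of local coefficients on the target. Kan and Thurston \cite{KT} proved that every connected complex receives an acyclic map from an aspherical one. Finite versions are due to Baumslag, Dyer and Heller \cite{BDH} and to Maunder \cite{M}, and a locally $CAT(0)$ version to Leary \cite{L}. Leary asked whether $CAT(-1)$ groups, or at least hyperbolic groups, suffice for finite complexes (see Bestvina's list \cite{Be}). Our main result gives a positive answer.

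\begin{wtw}[Theorem \ref{main} and Corollary \ref{cat} in Section \ref{appl}]
For every $k\geq 7$ and every finite simplicial complex $P$ there are a finite $k$-large complex $D$, with $\dim D=\dim P$, and an acyclic map $D\to P$. One can choose $D$ to be piecewise hyperbolic and locally $CAT(-1)$.
\end{wtw}

To our knowledge the question was open beyond low dimensions, even for hyperbolic groups and constant integral coefficients. The constructions quoted above use direct products, and so they contain flats. Hyperbolization procedures \cite{DJ,CD} give maps that are onto on homology but have large kernels. In \cite[Section 21]{JS} every finite complex is realized, up to homotopy, as the orbit space of a proper action of a hyperbolic group. This prescribes rational homology, and the groups have torsion. Dehn filling gives control in low degrees; see Fournier-Facio and Sauer \cite{FS} for a recent example.

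The method also gives a hyperbolic version of the embedding theorem of \cite{BDH}.

\begin{wtw}[Theorem \ref{embed} in Section \ref{appl}]
Every torsion-free hyperbolic group is a malnormal quasiconvex subgroup of an acyclic torsion-free hyperbolic group.
\end{wtw}

For the boundaries studied in \cite{O} we obtain the following.

\begin{wtw}[Theorem \ref{bdry} in Section \ref{appl}]
For every finite connected complex $P$ there are a locally finite $7$-systolic complex $X$ of dimension $\dim P+1$ and a map $\partial X\to P$ inducing an isomorphism on \v Cech cohomology.
\end{wtw}

As in \cite{M,L}, we replace simplices by acyclic pieces (Section \ref{cones}). This reduces the problem to finding an acyclic $k$-large filling of one homology $d$-sphere $S$ for each $d$. Some filling $G$ is easy to find. But $G$ has homology of its own, and filling its cycles by further copies of $G$ creates more homology than it kills.

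We get around this by counting. In Section \ref{links} we construct a $d$-dimensional complex $X$ that contains many more spheres than it has simplices, with any two of the spheres overlapping in at most a simplex. One copy of $G$ for each $d$-simplex of $X$ makes all these spheres null-homologous. Joining a null-homologous sphere to a cycle kills that cycle and creates no new homology in degree $d$, and there are enough spheres to treat all the copies of $G$. This is carried out in Section \ref{cells}.

The one substantial input is the existence of $k$-large chamber complexes \cite{JS}. The collars of Section \ref{cones} are modelled on the projections between spheres defined in \cite{O}. Lemma \ref{many} combines the basic construction of Davis \cite{D} with an acyclicity argument of the kind used for hypergraph covers by Otto \cite{Ot}.

\section{Preliminaries}

\subsection{Simplicial complexes}
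Complexes are simplicial, and they are finite unless stated otherwise. We write $P'$ for the barycentric subdivision of $P$, $P^{(j)}$ for its $j$-skeleton, and $*$ for the join. Distances are measured in the $1$-skeleton. A path or a cycle is \emph{induced} if it is a full subcomplex. A complex is \emph{acyclic} if it has the integral homology of a point. A \emph{homology equivalence} is a map inducing an isomorphism on integral homology. An acyclic map between connected complexes is onto on fundamental groups, as one sees in degree $0$ with group ring coefficients.

\subsection{Systolic complexes and groups}
Full subcomplexes of a $k$-large complex are $k$-large, and so are links and cones. A connected, simply connected complex with $k$-large links is \emph{$k$-systolic}. We use two results of Januszkiewicz and \'Swi\k{a}tkowski.

\begin{tw}[{\cite[Theorems 2.1, 4.1 and 14.1]{JS}}]\label{js1}
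Let $X$ be a connected $k$-large complex, where $k\geq 7$.
\begin{enumerate}
\item $X$ is aspherical and $\pi_1X$ is hyperbolic.
\item Let $Y\subset X$ be a connected full subcomplex containing every induced path of length $2$ with ends in $Y$. Then $\pi_1Y\to\pi_1X$ is injective.
\item If $k$ is large enough in terms of $\dim X$, then $X$ is locally $CAT(-1)$ when its simplices are regular hyperbolic simplices of edge length $1$.
\end{enumerate}
\end{tw}

\begin{tw}[{\cite[Proposition 19.1, Corollary 19.2 and their proofs]{JS}}]\label{js2}
For all $m\geq 2$, $q\geq 2$ and $K\geq 6$ there is a finite $K$-large complex $\mathcal B$, with vertices coloured by $m$ colours, such that each maximal simplex (chamber) has exactly one vertex of each colour, and each codimension one face of a chamber lies in exactly $q$ chambers. For $q=2$ one can choose $\mathcal B$ to be an orientable pseudomanifold.
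\end{tw}

These complexes are finite developments of simplices of groups in which the top group is trivial and the groups of codimension one faces have order $q$. Orientability means that the chambers can be given signs so that two chambers with a common codimension one face have opposite signs.

\subsection{Gluing}
From now on $k\geq 7$ is fixed, and \emph{large} means $k$-large.

Let $Y$ be a full subcomplex of $X$. A \emph{bridge} of $Y$ is an induced path of length between $2$ and $k-3$ whose ends lie in $Y$ and whose other vertices lie outside $Y$. We call $Y$ \emph{convex} if it is full and has no bridges. In that case every induced path of length at most $k-3$ with ends in $Y$ lies in $Y$. It follows that a convex subcomplex of a convex subcomplex is convex. Simplices are convex.

\begin{lem}\label{link}
A full subcomplex $Y$ of a large complex $X$ is convex if and only if $X\cup (x*Y)$ is large, where $x$ is a new vertex.
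\end{lem}

\begin{proof}
The union is flag because $Y$ is full. Its induced cycles through $x$ of length $4,\dots,k-1$ are exactly the bridges of $Y$ closed up by $x$.
\end{proof}

\begin{lem}\label{glue}
Let $Z$ and $A$ be large, let $Q\subset Y$ be full subcomplexes of $A$, and let $f\colon Y\to Z$ be simplicial. Assume that:
\begin{enumerate}
\item if two vertices of $Y$ are at distance less than $k$ in $A$ and their images are equal (respectively adjacent), then they are equal (respectively adjacent);
\item every bridge of $Y$ in $A$ has both ends in $Q$;
\item $f$ maps $Q$ isomorphically onto a convex subcomplex of $Z$.
\end{enumerate}
Then $Z\cup_fA$ is a large complex containing $Z$ as a full subcomplex. If $Q=\emptyset$, then $Z$ is convex in it.
\end{lem}

\begin{proof}
Call the vertices of $A$ outside $Y$ new. Every simplex of $A$ outside $Y$ has a new vertex. By (1), the set consisting of a new vertex and its neighbours is mapped injectively to $Z\cup_fA$, and no edges are created within it. Hence $Z\cup_fA$ is a flag simplicial complex and $Z$ is full in it.

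Let $\gamma$ be an induced cycle of length $4,\dots,k-1$. Since $Z$ and $A$ are large, $\gamma$ has both new vertices and vertices in $Z$. So it consists of arcs in $Z$ and of \emph{excursions}, that is, arcs with ends in $Z$ and new inner vertices. Each excursion lifts to a path in $A$ with ends in $Y$.

Suppose that the ends of some excursion are equal or adjacent. Then $\gamma$ is this excursion, possibly with one more edge. By (1) it lifts to an induced cycle in $A$, which is impossible.

So every excursion lifts to a bridge, and by (2) the ends of this bridge are in $Q$. The remaining arcs of $\gamma$ are induced paths in $Z$ of length at most $k-3$ with ends in $f(Q)$. By (3) they lie in $f(Q)$. Thus $\gamma$ again lifts to an induced cycle in $A$, a contradiction.

Finally, a bridge of $Z$ would lift to a bridge of $Y$, and there are none if $Q=\emptyset$.
\end{proof}

Most often we use the following case: if $Y$ is convex in $A$ and full in $Z$, then $Z\cup_YA$ is large and $Z$ is convex in it.

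\section{Cones and collars}\label{cones}

We define by recursion on $j$ a homology $j$-sphere $S^j$, and we say what it means to fill it by an acyclic cell $E^j$. Throughout the paper $S^j$ denotes this complex, not the usual sphere.

Suppose that pairs $(E^j,S^j)$ are given for $j<d$. Let $Z$ be a complex with ordered vertices, and let $T\subset Z$ be a subcomplex of dimension at most $d$. We form a complex $Z[T]$ as follows. Add a new vertex $o$, the \emph{apex}, and put $E_\emptyset=\{o\}$. For a simplex $\sigma$ of $T$ put
$$S_\sigma=\sigma\cup\bigcup_{\tau\subsetneq\sigma}E_\tau ,$$
where $\tau=\emptyset$ is allowed. For the simplices $\sigma$ of dimension $j<d$, taken in order of increasing dimension, attach a copy $E_\sigma$ of $E^j$ along $S_\sigma$. Here $S^j$ is by definition the complex $S_\sigma$ of a single $j$-simplex, and the order of vertices identifies each $S_\sigma$ with $S^j$. This also defines $S^d$. Nothing is attached along the complexes $S_\sigma$ with $\dim\sigma=d$.

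Each $E^j$ comes with a $(j+1)$-chain $e^j$. We write $e(\sigma)$ for its copy in $E_\sigma$, put $e(\emptyset)=o$, and extend $e$ linearly. Using augmented chains, put
$$z_\sigma=\sigma-e(\partial\sigma).$$
We denote by $z^j$ the corresponding chain in $S^j$.

\begin{de}\label{celldef}
We say that $E^j\supset S^j$ is a \emph{cell} if $E^j$ is large, acyclic and of dimension $j+1$, the subcomplex $S^j$ is convex in it, and $e^j$ has coefficients in $\{0,\pm1\}$ and satisfies $\partial e^j=z^j$.
\end{de}

For example, $S^0$ consists of two points, and we take for $E^0$ a path of length $k$ joining them. Then $S^1$ is a cycle of length $2k+1$.

\begin{lem}\label{cone}
Assume that cells $E^j$ exist for $j<d$, and let $T\subset Z$ be as above.
\begin{enumerate}
\item Each $S_\sigma$ is full in $Z[T]$. If $Z$ is large, then $Z[T]$ is large and $Z$ is convex in it.
\item Sending all new vertices to $o$ gives a homology equivalence
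$$Z[T]\to Z\cup (o*T^{(d-1)}).$$
\item $S^d$ is a large $d$-dimensional homology $d$-sphere. The chain $z^d$ is a fundamental cycle of it, with coefficients in $\{0,\pm1\}$.
\item Every large complex $L$ of dimension less than $d$ is a convex subcomplex of an acyclic large complex of dimension $\dim L+1$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $S^j$ is full in $E^j$, a simplex added with $E_\tau$ has a vertex added with $E_\tau$. So $S_\sigma$ is full at every stage, and (1) follows from Lemma \ref{glue}.

We prove (2) by induction on $d$. The map sends $(E_\sigma,S_\sigma)$ to $(o*\sigma,\partial(o*\sigma))$. It is a homology equivalence on $S_\sigma$ by induction, and on $E_\sigma$ because $E_\sigma$ is acyclic. Now (2) follows from the Mayer--Vietoris sequence.

Taking for $Z=T$ a $d$-simplex $\sigma$ shows that $S^d$ is a large homology $d$-sphere. From $\partial e(\tau)=\tau-e(\partial\tau)$ we get $\partial z_\sigma=0$. The chains $e(\tau)$, for the facets $\tau$ of $\sigma$, are supported on disjoint sets of $d$-simplices, none of which is $\sigma$. So $z_\sigma$ has coefficients in $\{0,\pm 1\}$, and the coefficient of $\sigma$ is $1$. This proves (3). For (4) take $L[L]$.
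\end{proof}

Let $\Pi$ be a finite poset with order complex $|\Pi|$. A \emph{block complex over} $\Pi$ is a complex $D=\bigcup_{a\in\Pi}D_a$ built as follows. Going through $\Pi$ from the bottom up, we attach along $\partial D_a=\bigcup_{b<a}D_b$ a large acyclic complex $D_a$ in which $\partial D_a$ is convex. A vertex $y$ of $D$ lies in $D_a\setminus\partial D_a$ for exactly one $a$, which we call $t(y)$. For a downward closed set $\Pi_0\subset\Pi$ put $D_{\Pi_0}=\bigcup_{a\in\Pi_0}D_a$.

\begin{lem}\label{block}
A block complex $D$ is large, and each $D_{\Pi_0}$ is convex in it. The function $t$ is a simplicial map $D\to|\Pi|$ with $t^{-1}|\Pi_0|=D_{\Pi_0}$, and each restriction $D_{\Pi_0}\to|\Pi_0|$ is acyclic. If cells $E^j$ exist for $j<\dim|\Pi|$, then there is a block complex over $\Pi$ in which each $D_a$ has the dimension of $|\Pi_{\leq a}|$.
\end{lem}

\begin{proof}
We use induction on the size of $\Pi$. Given $\Pi_0\neq\Pi$, choose a maximal element $a$ of $\Pi$ outside $\Pi_0$. By induction $D_{\Pi\setminus a}$ is large, and $\partial D_a$ and $D_{\Pi_0}$ are convex in it. Lemma \ref{glue} now gives the first assertion.

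The vertices of a simplex of $D_a$ either have $t=a$ or together span a simplex of $\partial D_a$. So $t$ is simplicial, and the formula for preimages holds. Every local system is constant on the cone $|\Pi_{\leq a}|$, and $D_a$ is acyclic. Hence $D_a\to|\Pi_{\leq a}|$ is acyclic, and the Mayer--Vietoris sequence gives the same for $D\to|\Pi|$. The last assertion follows from Lemma \ref{cone}(4).
\end{proof}

Now let $L$ be a large complex, and let $\Pi$ be the set of its simplices ordered by \emph{reverse} inclusion, so that $|\Pi|=L'$. Let $D$ be a block complex over $\Pi$. A vertex $y$ lies in $D_\tau$ exactly when $\tau\subset t(y)$. The \emph{collar} of $L$ with \emph{far end} $D$ is the complex
$$C=\bigcup_\tau\ \tau*D_\tau\ \subset\ L*D .$$
If the blocks have the dimensions given by Lemma \ref{block}, then $\dim D=\dim L$ and $\dim C=\dim L+1$.

\begin{lem}\label{collar}
The collar $C$ is large, $L$ is convex in $C$, and $D$ is full in $C$. Moreover $C$ collapses onto $L$, and the inclusion $D\to C$ is a homology equivalence.
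\end{lem}

\begin{proof}
Clearly $L$ and $D$ are full. By Lemma \ref{link} it is enough to show that $C\cup(x*L)$ is large. It is flag, because $L$ and $D$ are flag and $D_\tau=\bigcap_{v\in\tau}D_v$ is full in $D$.

Let $\gamma$ be an induced cycle of length $4,\dots,k-1$. It lies neither in $D$ nor in $x*L$. Let $y_1,\dots,y_j$ be a maximal arc of $\gamma$ in $D$, and let $v,w\in L$ be the vertices before and after it, possibly equal. Then $y_1\in D_v$ and $y_j\in D_w$. If $j=1$, then $v,y_1,w$ span a triangle. Suppose $j\geq 2$. The arc is an induced path of length at most $k-3$, and $D_v\cup D_w$ is convex in $D$ by Lemma \ref{block}. So the edge $y_1y_2$ lies in $D_v$ or in $D_w$, and it spans a triangle with $v$ or with $w$. But an induced cycle of length at least $4$ contains no triangle.

The simplices of $C$ that meet $D$ in a given simplex $\rho$ are the joins of $\rho$ with the faces, including the empty one, of the nonempty simplex $\bigcap_{y\in\rho}t(y)$. We can collapse them away in order of decreasing $\dim\rho$. Finally, $C$ is obtained from $D$ by attaching the pairs $(\tau*D_\tau,\partial\tau*D_\tau)$. These have trivial homology because $D_\tau$ is acyclic.
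\end{proof}

\section{Complexes with many equal links}\label{links}

\begin{lem}\label{many}
Let $L$ be large, let $\mathcal M$ be a set of at least two maximal simplices of $L$, and let $q\geq 2$. There is a large complex $N$ with a nonempty family of pairwise nonadjacent vertices $x_c$, $c\in\mathcal C$, such that:
\begin{enumerate}
\item the complex $X$ obtained from $N$ by deleting all $x_c$ is the union of their links $L_c$, and there is a simplicial map $X\to L$ which is an isomorphism on each $L_c$;
\item for $s\in\mathcal M$, the copy of $s$ in $L_c$ lies in exactly $q$ of these links;
\item if $q=2$, there are signs $\varepsilon(c)$ such that two links sharing a copy of some $s\in\mathcal M$ have opposite signs.
\end{enumerate}
\end{lem}

\begin{proof}
Take $\mathcal B$ from Theorem \ref{js2}, with $\mathcal M$ as the set of colours and with $K=k|\mathcal M|$. Let $\mathcal C$ be its set of chambers. For $c\in\mathcal C$ and a vertex $v$ of $L$, let $c|v$ be the face of $c$, possibly empty, spanned by the vertices whose colour does not contain $v$. Let $L_c$ be the copy of $L$ with vertices $(v,c|v)$. Put $X=\bigcup L_c$, $N_c=x_c*L_c$ and $N=\bigcup N_c$. Then (1) holds.

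Suppose that the chambers $c,c'$ have different vertices of colour $s$. Then a common vertex $(v,c|v)$ of $L_c$ and $L_{c'}$ must have $v\in s$. Hence
\begin{equation}\label{meet}
N_c\cap N_{c'}\ \text{is a simplex or is empty, for } c\neq c'.
\end{equation}
It also follows that $L_c$ and $L_{c'}$ share the copy of $s$ exactly when $c$ and $c'$ differ at most in colour $s$. This gives (2) and (3).

It remains to show that $N$ is large. Each $N_c$ is large and is full in $N$. Assign to each vertex $u$ of $N$ a face $F(u)$ of $\mathcal B$, by $F(x_c)=c$ and $F(v,c|v)=c|v$. Then $u\in N_c$ if and only if $F(u)\subset c$. If some vertices of $N$ are pairwise adjacent, then their faces lie pairwise in common chambers. As $\mathcal B$ is flag, these faces all lie in one chamber $c$, and so the vertices span a simplex of $N_c$. Thus $N$ is flag.

Let $\gamma$ be an induced cycle in $N$ of length $4,\dots,k-1$. The faces $F(u)$, $u\in\gamma$, have fewer than $K$ vertices in total. So these vertices induce a chordal graph in $\mathcal B$. The maximal cliques of a chordal graph can be arranged as the nodes of a tree so that the nodes containing any given vertex form a subtree \cite{Ga}. For $u\in\gamma$, the nodes containing $F(u)$ form a nonempty subtree $\Theta_u$, and adjacent vertices of $\gamma$ have intersecting subtrees.

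If all the $\Theta_u$ have a common node, then $\gamma$ lies in one $N_c$, which is impossible. So by the Helly property two of them, $\Theta_u$ and $\Theta_{u'}$, are disjoint. Choose an edge $BB'$ of the tree separating them. Each of the two arcs of $\gamma$ from $u$ to $u'$ has an inner vertex whose subtree contains this edge. Call these vertices $w$ and $w'$; they are distinct and not adjacent. Choose chambers $c\supset B$ and $c'\supset B'$. They are distinct, because $B\cup B'$ is not a clique. Both $w$ and $w'$ lie in $N_c\cap N_{c'}$, which contradicts \eqref{meet}.
\end{proof}

The case $q=2$ gives a first filling of $S^d$, which is not yet acyclic.

\begin{lem}\label{fill}
Assume that $d\geq1$ and that cells $E^j$ exist for $j<d$. Let $\sigma$ be the $d$-simplex from which $S^d$ was built. There is a large complex $G$ of dimension $d+1$ such that:
\begin{enumerate}
\item $S^d$ is convex in $G$, and $z^d$ bounds in $G$ a chain with coefficients in $\{0,\pm1\}$;
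\item $G$ has a subcomplex $T_G$ of dimension at most $d$, with $T_G\cap S^d=S^d\setminus\operatorname{int}\sigma$, such that $T_G\to G$ is a homology equivalence.
\end{enumerate}
\end{lem}

\begin{proof}
Apply Lemma \ref{many} with $L=S^d$, with $q=2$, and with $\mathcal M$ the support of $z^d$. Join $c,c'\in\mathcal C$ by an edge of colour $s$ if $L_c$ and $L_{c'}$ share a copy of $s\in\mathcal M$. Each $c$ has exactly one edge of each colour. Fix $c_0$, normalize the signs so that $\varepsilon(c_0)=1$, and let $\mathcal C_0$ be the component of $c_0$. Put
$$G=X\cup\bigcup_{c\in\mathcal C_0\setminus c_0}x_c*L_c ,$$
and identify $S^d$ with $L_{c_0}$. Then $G$ is a full subcomplex of $N$, so it is large, and $S^d$ is convex in it by Lemma \ref{link}. Let $z_c$ be the copy of $z^d$ in $L_c$. We have $\sum_{c\in\mathcal C_0}\varepsilon(c)z_c=0$. So $z_{c_0}$ bounds the chain $-\sum_{c\in \mathcal C_0\setminus c_0}\varepsilon(c)\,x_c*z_c$, which proves (1).

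The edges of any two colours form disjoint cycles. Hence any two neighbours of $c_0$ are joined in $\mathcal C_0\setminus c_0$, and this graph is connected. Choose a spanning tree of $\mathcal C_0$ in which the root $c_0$ is a leaf, attached by the edge of colour $\sigma$. For $c\in\mathcal C_0\setminus c_0$ let $s_c$ be the $d$-simplex corresponding to the edge from $c$ to its parent. It lies in no links other than those of $c$ and its parent. Let $T_G$ be $X$ with the interiors of all $s_c$ removed.

The homology $H_*(G,X)$ is free on the chains $x_c*z_c$, in degree $d+1$. The homology $H_*(X,T_G)$ is free on the simplices $s_c$, in degree $d$. The boundary of $x_c*z_c$ is $\pm s_c$ plus a combination of the simplices $s_{c'}$ for the children $c'$ of $c$. So the boundary map is triangular with diagonal entries $\pm1$, and $H_*(G,T_G)=0$.
\end{proof}

\section{Acyclic cells}\label{cells}

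We first construct the pieces that will join cycles to null-homologous spheres.

\begin{lem}\label{plug}
Assume that $d\geq1$ and that cells $E^j$ exist for $j<d$. There is a large complex $A$ of dimension $d+1$, with full subcomplexes $Q\subset Y$, such that $\dim Q=d$, every bridge of $Y$ has both ends in $Q$, and the following holds.
\begin{enumerate}
\item If $d\geq 2$, then $Y=S^d\sqcup Q$. The distance from $S^d$ to $Q$ is at least $k$, and both include into $A$ by homology equivalences.
\item If $d=1$, then $A$ is a disc and $Y$ is its boundary. This boundary is a union of two paths $Q$ and $R$ with common ends, where $R$ has length $6k+3$. Moreover, an induced path of length $2,\dots,k-1$ that meets $Y$ exactly in its ends has both ends in $Q$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $d\geq2$. Take a collar of $S^d$, then a collar of its far end, and so on, $k$ times. Let $A$ be their union and $Q$ the last far end. By Lemmas \ref{collar} and \ref{glue}, $A$ is large and $S^d$ is convex in it. The other assertions follow from Lemma \ref{collar}, since an edge joins only vertices in equal or consecutive layers.

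Let $d=1$. Take a path $R^+$ of length $8k+3$, and let $R$ be its middle part of length $6k+3$. We apply Lemma \ref{collar} with $k+2$ in place of $k$. The blocks of edges are points and the blocks of vertices are paths of length $k+2$; the block of an end vertex has one free end. The collar of a path is then a triangulated strip whose far end is again a path. Stacking $k$ such collars on $R^+$ gives a large disc $A_0$. In it $R^+$ is full, and no induced path of length $2,\dots,k-1$ meets $R^+$ exactly in its ends.

The vertices of $\partial A_0$ outside $R^+$ are at distance at least $k$ from $R$. This is clear for the last layer. For the two sides, give each vertex of $R^+$ its position along $R^+$, and give each later vertex $y$ the mean position of the vertices of $t(y)$. Positions of adjacent vertices differ by at most $1$, and the vertices on the sides have the positions of the ends of $R^+$.

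In particular no chord of $\partial A_0$ has an end in $R$. As long as the boundary has a chord, we cut off along it the part of the disc that does not contain $R$. This creates no new boundary vertices. Let $A$ be the resulting disc and $Q$ the closure of $\partial A\setminus R$. If a path as in (2) had an end in $R$, then its other end would be in $R^+$, which we have excluded.
\end{proof}

\begin{tw}\label{exist}
Cells $E^d$ exist for all $d\geq0$.
\end{tw}

\begin{proof}
We have defined $E^0$. Let $d\geq1$ and assume that $E^j$ exists for $j<d$. Take $G$ from Lemma \ref{fill} and $(A,Y,Q)$ from Lemma \ref{plug}. Apply Lemma \ref{many} to $L=Q$, with all maximal simplices as $\mathcal M$, and with a number $q$ to be chosen in Step 2. We obtain a $d$-dimensional complex $X$ and vertices $x_c$ with links $Q_c\subset X$.

We will build complexes $X\subset Z_1\subset Z_2\subset Z_3\subset E^d$. Alongside them we keep some cone vertices, called \emph{markers}, starting with the $x_c$. Markers do not belong to these complexes, and nothing is ever attached to them. Every gluing is performed with the markers present, and it produces a large complex. By Lemma \ref{link}, the link of a marker is therefore convex in the rest of the complex at every stage.

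\medskip
\emph{Step 1: making the cycles of $X$ bound.}
Form $X[X]$, with apex $o$. For every $d$-simplex $\tau$ of $X$ attach a copy $G_\tau$ of $G$ along $S_\tau$. Add one more copy $G_\infty$, disjoint from the rest, with a new marker $x_\infty$ coning off its subcomplex $S^d$. If $d=1$, attach also two free edges $ow_1$ and $ow_2$. Call the result $Z_1$. Largeness is preserved by Lemmas \ref{link}, \ref{glue} and \ref{cone}.

For a $d$-chain $u=\sum a_\tau\tau$ of $X$ we have $u-e(\partial u)=\sum a_\tau z_\tau$, and each $z_\tau$ bounds in $G_\tau$. Therefore
\begin{equation}\label{null}
u-e(\partial u)\ \text{ bounds in } Z_1 \text{, for every $d$-chain $u$ of $X$.}
\end{equation}
In particular every $d$-cycle of $X$ bounds in $Z_1$.

\medskip
\emph{Step 2: counting.}
Let $T\subset Z_1$ be obtained by deleting, from each copy of $G$, the open simplices that are not in $T_G$. In $G_\tau$ the only deleted simplex of $S_\tau$ is $\tau$ itself, and $\tau$ lies in no other copy of $G$. So $T$ is a subcomplex of dimension at most $d$, and the chain complex of $(Z_1,T)$ is a direct sum of copies of that of $(G,T_G)$. Hence $T\to Z_1$ is a homology equivalence.

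Write $\#$ for the number of simplices. Each simplex of $X$ contributes to $Z_1$ one copy of a cell or one copy of $G$. So $\#T\leq\lambda\,\#X$, where $\lambda$ depends only on $G$ and on the cells $E^j$ with $j<d$. Every simplex of $X$ lies in at least $q$ of the links $Q_c$, so $q\,\#X\leq|\mathcal C|\,\#Q$. Neither $\lambda$ nor $Q$ depends on $q$, and we choose $q\geq\lambda\,\#Q$. Then $\#T\leq|\mathcal C|$. We can therefore assign to the $d$-simplices $\sigma$ of $T$ pairwise distinct elements $c(\sigma)\in\mathcal C$.

\medskip
\emph{Step 3: killing the homology in degree $d$.}
Let $Z_2=Z_1[T]$, with apex $o'$. For simplices of $T$, the symbols $S_\sigma$ and $z_\sigma$ now refer to this second construction. By Lemma \ref{cone}(2) and Step 2, $Z_2$ has the homology of $T\cup(o'*T^{(d-1)})$. So its reduced homology is concentrated in degree $d$, where it is free on the cycles $z_\sigma$ of the $d$-simplices $\sigma$ of $T$.

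For each such $\sigma$ in turn we delete the marker $x_c$, where $c=c(\sigma)$, and attach a copy of $A$ along a map $f\colon Y\to Z_2$. On $Q$ the map $f$ is the isomorphism onto $Q_c$. Conditions (2) and (3) of Lemma \ref{glue} then hold, and we have to define $f$ on the rest of $Y$ and check condition (1). Note that earlier attachments create no edges between vertices of $Z_2$.

If $d\geq2$, let $f$ map $S^d$ isomorphically onto $S_\sigma$. Condition (1) holds because $S_\sigma$ and $Q_c$ are full, and $S^d$ is at distance at least $k$ from $Q$. The homology of $(A,Y)$ is $\mathbb Z$ in degrees $1$ and $d+1$, and zero otherwise. The generator in degree $d+1$ has boundary $\pm z_\sigma$ plus a $d$-cycle of $Q_c$. By \eqref{null} this is homologous in $Z_2$ to $\pm z_\sigma$.

If $d=1$, let $a,b$ be the ends of the path $Q_c$, and choose $w\in\{w_1,w_2\}$ with $w\notin\sigma$. Let $f$ map $R$ to the walk
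$$a\rightsquigarrow o\to w\rightsquigarrow o'\xrightarrow{\ S_\sigma\ }o'\rightsquigarrow w\to o\rightsquigarrow b .$$
Here the wavy arrows are the copies of $E^0$, of length $k$, joining a vertex to an apex. The middle arrow goes once around $S_\sigma$, and the other two arrows are the edge $ow$. The total length is $6k+3$. Suppose that two vertices of $Y$ are at distance less than $k$ in $A$. By Lemma \ref{plug}(2), either they lie on a subpath of $R$ of length less than $k$, or both lie in the union of $Q$ with the two end segments of $R$ of length $k-1$. The map $f$ embeds each of these sets as a full subcomplex; at $o'$ this uses $w\notin\sigma$. So condition (1) holds. As a chain, the boundary of the disc $A$ is mapped to $\pm z_\sigma\pm(u-e(\partial u))$, where $u$ is the path $Q_c$. By \eqref{null} this is again homologous to $\pm z_\sigma$.

Let $Z_3$ be the result of all these attachments. In both cases the boundary map $H_{d+1}(Z_3,Z_2)\to H_d(Z_2)$ is an isomorphism. If $d=1$, it follows that $Z_3$ is acyclic, and we put $E^1=Z_3$.

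\medskip
\emph{Step 4: the remaining loops.}
If $d\geq 2$, the only reduced homology of $Z_3$ is $H_1(Z_3)\cong H_1(Z_3,Z_2)$, which is free with one generator for each copy of $A$. Represent this generator by an embedded cycle $\gamma$, consisting of a shortest path in $A$ from $S^d$ to $Q$ and a simple path in $Z_2$. Since $\dim\gamma<d$, the operation $Z\mapsto Z[\gamma]$ preserves largeness and has the same effect on homology as attaching a disc along $\gamma$. Applying it to all these cycles gives an acyclic complex $E^d$.

\medskip
The complex $E^d$ is large and has dimension $d+1$. It contains $S^d$ as the link of the marker $x_\infty$, so $S^d$ is convex in it. For $e^d$ we take the chain in $G_\infty$ given by Lemma \ref{fill}(1).
\end{proof}

\section{Hyperbolic groups and ideal boundaries}\label{appl}

\begin{tw}\label{main}
For every $k\geq7$ and every finite simplicial complex $P$ there are a finite $k$-large complex $D$, with $\dim D=\dim P$, and an acyclic simplicial map $t\colon D\to P'$. Moreover, for each subcomplex $P_0\subset P$ the preimage $t^{-1}(P_0')$ is convex, and it is mapped acyclically to $P_0'$.
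\end{tw}

\begin{proof}
By Theorem \ref{exist} we may apply Lemma \ref{block} to the set of simplices of $P$, ordered by inclusion.
\end{proof}

\begin{cor}\label{cat}
For every finite connected complex $P$ there are a finite piecewise hyperbolic, locally $CAT(-1)$ complex $D$ of the same dimension and an acyclic map $D\to P$. In particular $P$ has the homology, and the cohomology ring, of a torsion-free hyperbolic group.
\end{cor}

\begin{proof}
The dimension of $D$ in Theorem \ref{main} does not depend on $k$. So we can choose $k$ as required by Theorem \ref{js1}(3).
\end{proof}

The next result concerns arbitrary torsion-free hyperbolic groups, which need not be systolic.

\begin{tw}\label{embed}
Every torsion-free hyperbolic group $H$ is a malnormal quasiconvex subgroup of an acyclic torsion-free hyperbolic group.
\end{tw}

\begin{proof}
First let $Y$ be a connected convex subcomplex of a connected large complex $X$. We claim that $\Lambda=\pi_1Y$ is a malnormal quasiconvex subgroup of $\Gamma=\pi_1X$. It is a subgroup by Theorem \ref{js1}(2). The double $X\cup_YX$ is large, so $\Gamma*_\Lambda\Gamma$ is hyperbolic. The Dehn function of such a double bounds the distortion of $\Lambda$ in $\Gamma$ \cite[III.$\Gamma$.6.20]{BH}, so $\Lambda$ is quasiconvex. Suppose that $g\in\Gamma\setminus\Lambda$ and $1\neq h\in\Lambda\cap g^{-1}\Lambda g$, and let $\bar g$ be the copy of $g$ in the second factor. Then $h$ and $g^{-1}\bar g$ generate $\mathbb Z^2$, which is impossible. This proves the claim.

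Let $Z$ be the barycentric subdivision of a finite $K(H,1)$, and let $n=\dim Z$. Order its vertices compatibly with the dimensions of the corresponding simplices. Form $Z[Z]$ with $d>n$, so that a cell is attached for every simplex. It is acyclic by Lemma \ref{cone}(2).

The folding of $Z$ onto an $n$-simplex $\Delta$ preserves the order on each simplex, so it extends to a map $Z[Z]\to\Delta[\Delta]$. This map sends each $S_\sigma$ isomorphically onto some $S_\tau$. By Lemma \ref{glue}, $S_\tau$ is convex in $\Delta\cup S_\tau$, which is convex in the large complex $\Delta[\Delta]$. By the claim, $\pi_1S_\sigma$ is injective and undistorted in $\pi_1\Delta[\Delta]$ when $\dim\sigma\geq1$. Hence it is injective and undistorted in the fundamental group of every connected subcomplex of $Z[Z]$ containing $S_\sigma$.

Now follow the construction of $Z[Z]$. Attaching the paths $E_v$ replaces $H$ by its free product with a free group. Each later step amalgamates the group obtained so far with $\pi_1E_\sigma$ along $\pi_1S_\sigma$. This subgroup is undistorted on both sides, and by the claim it is malnormal in $\pi_1E_\sigma$. So each step preserves asphericity, and the old group is malnormal in the new one. By the combination theorem \cite{BF,KM}, the new group is hyperbolic and the old one is quasiconvex in it. Thus $\pi_1Z[Z]$ has the required properties.
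\end{proof}

Finally we return to ideal boundaries. Let $X$ be a locally finite, finite dimensional $7$-systolic complex with a base vertex. By \cite[Lemma 4.1]{O}, $\partial X$ is the inverse limit of the combinatorial spheres about that vertex. The bonding map sends a vertex $y$ to the barycentre of the simplex spanned by the neighbours of $y$ in the previous sphere, and it is extended simplicially.

\begin{tw}\label{bdry}
For every finite connected complex $P$ there are a locally finite $7$-systolic complex $X$ of dimension $\dim P+1$ and a map $\partial X\to P$ inducing an isomorphism on \v Cech cohomology, with any coefficients.
\end{tw}

\begin{proof}
Take $k=7$, and let $D_0\to P'$ be given by Theorem \ref{main}. For $i\geq1$ let $C_i$ be a collar of $D_{i-1}$, with far end $D_i$ of dimension $\dim P$. Put
$$X=(x*D_0)\cup C_1\cup C_2\cup\cdots .$$
By Lemmas \ref{collar} and \ref{glue}, each finite stage is large and collapses to a point. So $X$ is $7$-systolic. Its sphere of radius $i+1$ about $x$ is $D_i$, and the neighbours in $D_{i-1}$ of a vertex $y\in D_i$ span the simplex $t(y)$. Hence $\partial X$ is the inverse limit of the maps $t\colon D_i\to D_{i-1}'$. These maps are acyclic, and the result follows from the continuity of \v Cech cohomology.
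\end{proof}

\begin{rems}
{\bf 1)} A torsion-free hyperbolic group has a finite classifying space. Applying Corollary \ref{cat} to wedges of Moore spaces shows that this is the only restriction on its homology. That is, a sequence of abelian groups $A_1,A_2,\dots$ is the sequence of homology groups $H_1,H_2,\dots$ of such a group if and only if $\bigoplus A_i$ is finitely generated. By Theorem \ref{embed} there are acyclic hyperbolic groups of arbitrarily large cohomological dimension.

{\bf 2)} The boundaries in Theorem \ref{bdry} are strongly hereditarily aspherical, by the proof of \cite[Theorem 4.2]{O}. Taking $P$ to be the $n$-sphere, we get such boundaries of dimension $n$ with the cohomology of the $n$-sphere. We do not claim that the complexes in Theorem \ref{bdry} admit cocompact group actions.
\end{rems}

\noindent{\bf Question.}
Which graded abelian groups occur as the \v Cech cohomology of the ideal boundary of a $7$-systolic group?

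\end{document}
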